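\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
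\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}

\begin{document}

\title[Jacobians of abelian covers]{Isogenies between Jacobians of abelian covers of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H40, 14K02, 14F30}

\begin{abstract}
Let $S$ be a finite subset of the complex projective line. We show that finitely many correspondences on the line give rise to all homomorphisms between the Jacobians of the abelian covers branched in $S$. It follows that the simple factors of these Jacobians have bounded multiplicity, and that for general exponents all isogenies come from symmetries of $S$.
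\end{abstract}

\maketitle

\section{Introduction}

\noindent
The subject of this note is the isogeny decomposition of the Jacobians of the abelian covers of $\P^1$ with a fixed branch locus. For three branch points these Jacobians have complex multiplication, and the problem is a combinatorial one about CM types. For four or more points the Hodge numbers no longer determine the isogeny class. We use instead the crystalline Frobenius at a small auxiliary prime $p$, which multiplies the exponents of a cover by $p$. We begin with three consequences of the Main Theorem, which is stated in Section~\ref{ss:main}.

Throughout, $S\subset\P^1(\C)$ is a finite set with $|S|\ge3$ and $\infty\notin S$. We put $U=\P^1\setminus S$ and
\[
T=H^1(U,\Q/\Z)=\{\alpha\in(\Q/\Z)^S\mid \textstyle\sum_x\alpha_x=0\}.
\]
Let $Y_n\to\P^1$ be the smooth projective cover with group $H_1(U,\Z/n)$, and let $J_n$ be its Jacobian. The $Y_n$ are the generalized Fermat curves. Every abelian cover unramified outside $S$ is a quotient of one of them.

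An element $\alpha\in T$ of order $d$ defines the cyclic cover $y^d=\prod_x(z-x)^{d\alpha_x}$. Let $P_\alpha$ be the part of its Jacobian on which the deck group acts through faithful characters. Then $\Q(\zeta_d)$ acts on $P_\alpha$. The Jacobian $J_n$ is isogenous to a product of the $P_\alpha$, one for each cyclic subgroup of $T[n]$.

\subsection{Multiplicities}

Our first application bounds how often a simple factor can be repeated in the tower.

\begin{thm}\label{thm:mult}
There is a constant $c=c(S)$ such that no simple abelian variety has multiplicity larger than $c$ in the Jacobian of an abelian cover of $\P^1$ unramified outside $S$. If $\alpha\in T$ has order $d$, then every simple factor of $P_\alpha$ has dimension at least $\varphi(d)/2c$.
\end{thm}

In particular, only finitely many $P_\alpha$ have a simple factor of a given dimension.

\begin{rmk}
For $|S|=3$ the $Y_n$ are the Fermat curves. Their simple factors and the isogenies between them were determined by Koblitz--Rohrlich~\cite{KR78} for $n$ prime to $6$, and by Aoki~\cite{Aok91} in general. For $|S|\ge4$, decompositions into pieces coming from cyclic covers are given in \cite{Lib14} and \cite{CHQ15}. They do not control the simple factors of these pieces.

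Ekedahl and Serre~\cite{ES93} ask whether curves whose Jacobian is isogenous to a product of elliptic curves have bounded genus. Theorem~\ref{thm:mult} shows that this holds for the abelian covers of $\P^1$ with a fixed branch locus. Mordell--Weil groups of a fixed abelian variety $A$ in abelian towers of complex curves are studied in \cite{MW26}. For constant $A$ this is the study of $\Hom(J_n,A)$. The bound in Theorem~\ref{thm:mult} is uniform in $A$.
\end{rmk}

\subsection{Isogenies for general exponents}

The finite group $\Aut(U)$ acts on $T$, and $P_\alpha\cong P_{u\iota^*\alpha}$ for $\iota\in\Aut(U)$ and any integer $u$ prime to the order of $\alpha$. For general $\alpha$ there are no other coincidences.

\begin{thm}\label{thm:obv}
There is a finite union $\Theta\subset T$ of kernels of non-zero linear forms $H^1(U,\Z)\to\Z$, tensored with $\Q/\Z$, with the following properties. Let $\alpha\in T\setminus\Theta$ have order $d$.
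\begin{itemize}
\item[(1)] For $\beta\in T$, the varieties $P_\alpha$ and $P_\beta$ have a common simple factor if and only if $\beta=u\iota^*\alpha$ with $u\in(\Z/d)^\times$ and $\iota\in\Aut(U)$.
\item[(2)] If no $\iota\ne1$ maps $\alpha$ to a multiple of itself, then $P_\alpha$ is simple and $\End^0(P_\alpha)=\Q(\zeta_d)$.
\item[(3)] The field $\Q(\zeta_d)$ is its own commutant in $\End^0(P_\alpha)$. In particular, $P_\alpha$ is not of CM type if $|S|\ge4$.
\end{itemize}
\end{thm}

\begin{rmk}
Zarhin~\cite{Zar09} shows that the Jacobian of $y^p=f(z)$ has endomorphism ring $\Z[\zeta_p]$ under hypotheses on the Galois group of $f$ which include double transitivity. Xue and Yu~\cite{XY13} classify the endomorphism algebras which can occur for a class of covers with four branch points. Theorem~\ref{thm:obv} allows arbitrary degrees and makes no hypothesis on $S$, which may for instance consist of rational points.
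\end{rmk}

\subsection{Ranks of endomorphism rings}

The third application is a formula valid at every level.

\begin{thm}\label{thm:per}
There are finitely many triples of integers $(c_i,b_i,N_i)$ such that for all $n\ge1$
\[
\rank\End(J_n)=\sum_{i:\ N_i\mid n}c_i\,n^{b_i}.
\]
\end{thm}

The Picard number of $Y_n\times Y_n$ is $2+\rank\End(J_n)$, so it is given by a formula of the same shape.

\begin{rmk}
Such polynomial periodicity is known for Betti numbers and Hodge numbers of abelian covers, see \cite{Hir92}, \cite{SA94} and \cite{Bud09}. For the Picard number of a product of Fermat curves see \cite{Aok91}.
\end{rmk}

\subsection{Main Theorem}\label{ss:main}

The three theorems above follow from one finiteness statement.

\begin{thm}[Main Theorem]\label{thm:main}
There are finitely many curves in $\P^1\times\P^1$ such that, for every $n\ge 1$, the irreducible components of their preimages in $Y_n\times Y_n$ span $\End(J_n)\otimes\Q$.
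\end{thm}

Any two abelian covers are quotients of a common $Y_n$, so this also describes the homomorphisms between different Jacobians. Explicit curves with a similar role for Fermat surfaces are constructed in \cite{AS83}. To our knowledge Theorem~\ref{thm:main} is new for $|S|\ge4$. Our proof is not effective: it does not compute the curves, the constant $c$ or the set $\Theta$.

\medskip

Here is the idea of the proof. An endomorphism which exists for exponents $\alpha$ of large order $d$ also exists for all conjugates $u\alpha$. Take a prime $p\nmid d$ of size about $(\log d)^2$. Modulo $p$, the divided Frobenius determines the action of the endomorphism at $p\alpha$ from its action at $\alpha$, and this rule depends only on the integer parts of the exponents. The Hodge filtration at $p\alpha$, on the other hand, depends on the next digit of the exponents in base $p$. That digit can be changed by passing to a nearby conjugate. A dimension count then shows that the reduction of the endomorphism preserves many Hodge filtrations at once (Proposition~\ref{prop:digits}).

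In characteristic zero we show that the algebra preserving all these filtrations is triangular, with a diagonal part spanned by finitely many correspondences (Proposition~\ref{prop:line}). Endomorphism algebras of abelian varieties are semisimple, so only the diagonal part can occur. A separate argument is needed when the nearby conjugates move the source of a homomorphism much faster than its target (Proposition~\ref{prop:unbal}).

Several of these ideas have earlier sources. Dwork and Ogus~\cite{DO86} use Frobenius modulo $p^2$ to show that certain canonical liftings are not Jacobians, and Moonen~\cite{Moo10} applies this to cyclic covers. The $p$-adic continuity of Frobenius in the exponents is due to Dwork~\cite{Dwo83}. Playing the equidistribution of digits against a congruence is the method of Ferrero and Washington~\cite{FW79}. We use the Mellin transform in the form given by Loeser and Sabbah~\cite{LS91}.

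\section{Twisted de Rham cohomology}

\noindent
Let $k$ be the algebraic closure of $\Q(S)$ in $\C$. The curves $Y_n$ and all endomorphisms of the $J_n$ are defined over this countable field.

\subsection{Eigenspaces and correspondences}\label{ss:eig}

For $\alpha\in\Q^S$ with sum zero, choose branches $f^\alpha$ of $\prod_x(z-x)^{\alpha_x}$ which are multiplicative in $\alpha$. Put $\theta_\alpha=\sum_x\alpha_x\,dz/(z-x)$. We have
\[
H^1_{\rm dR}(Y_n/k)=\bigoplus_{\alpha\in T[n]}H(\alpha),
\]
where $H(\alpha)$ is represented by forms $f^\alpha\omega$ with $\omega$ a rational form on $\P^1$. The space $H(\alpha)$ is zero unless the support of $\alpha$ has at least three elements, and its dimension is less than $|S|$.

We identify $\End(J_n)\otimes k$ with its image $\mathsf E_n$ in $\End H^1_{\rm dR}(Y_n/k)$. This is a semisimple algebra containing the projectors $\pi_\alpha$ onto the $H(\alpha)$. The space
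\[
E(\alpha,\alpha')=\pi_{\alpha'}\mathsf E_n\pi_\alpha\subset\Hom(H(\alpha),H(\alpha'))
\]
does not depend on $n$. By semisimplicity it vanishes if and only if $E(\alpha',\alpha)$ does.

By a \emph{correspondence} we mean an irreducible curve $Z\subset\P^1\times\P^1$ over $k$ on which both projections are non-constant. Let $Z^\circ$ be the normalization of $Z\cap(U\times U)$. We call $Z$ \emph{admissible} for $(\alpha,\alpha')$ if $\pr_1^*\alpha=\pr_2^*\alpha'$ in $H^1(Z^\circ,\Q/\Z)$. After choosing lifts, this says that $\pr_1^*\theta_\alpha-\pr_2^*\theta_{\alpha'}=\dlog\xi$ for a unit $\xi$ on $Z^\circ$. We then have an element of $E(\alpha,\alpha')$, well defined up to a scalar:
\begin{equation}\label{eq:Z}
[Z]\colon f^\alpha\omega\mapsto f^{\alpha'}\pr_{2*}(\xi\pr_1^*\omega).
\end{equation}

The deck group of $Y_n\times Y_n$ permutes the components above $Z$ transitively, and their stabilizer is the image of $\pi_1(Z^\circ)$. So the $(\alpha,\alpha')$-part of their span is $k[Z]$ if $Z$ is admissible, and zero otherwise. Every endomorphism of $J_n$ comes from a divisor on $Y_n\times Y_n$, hence $E(\alpha,\alpha')$ is spanned by the admissible correspondences. The Main Theorem asserts that one finite set $\sZ$ of correspondences suffices for all $(\alpha,\alpha')$.

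The group $\Aut(k)$ acts on the second factor of $\End(J_n)\otimes k$. It preserves the span of the components above $Z$, and it sends $\pi_\alpha$ to $\pi_{u\alpha}$, where $u$ runs through $(\Z/n)^\times$. This proves:

\begin{lem}\label{lem:gal}
The dimension of $E(\alpha,\alpha')$, and the property that it is spanned by the admissible members of a given set $\sZ$, do not change when $(\alpha,\alpha')$ is replaced by $(u\alpha,u\alpha')$.
\end{lem}

\subsection{Lattices}\label{ss:lat}

From now on $C$ is the disjoint union of one or two copies $C_i$ of $\P^1$. On each $C_i$ we mark a subset $S_i\subset S$ with at least three elements. We put $\Sigma=\coprod S_i$ and $C^\circ=C\setminus\Sigma$. Let $V$ be the space of vectors $s=(s_x)_{x\in\Sigma}$ with sum zero on each $S_i$, and let $V_\Z$ be its lattice of integral points. A \emph{wall} is a hyperplane on which some $s_x$ takes a fixed integer value. For $\alpha=(\alpha_i)\in V_\Q$ off the walls, we write $H(\alpha)=\bigoplus H(\alpha_i)$ and $E(\alpha)=\bigoplus E(\alpha_i,\alpha_j)$. Then $E(\alpha)$ is a semisimple algebra.

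For $D\in\Z^\Sigma$, viewed as a divisor, let $H(s,D)$ be the first hypercohomology of the complex
\[
\sO_C(D)\xrightarrow{\ d+\theta_s\ }\Omega^1_C(\Sigma+D).
\]
This makes sense over any ring over which the marked points are disjoint sections. For $m\in V_\Z$, multiplication by $f^{-m}$ gives the \emph{shift}
\begin{equation}\label{eq:shift}
H(s,D)\cong H(s+m,D+m).
\end{equation}
For $D\le D'$, the inclusion of complexes induces
\begin{equation}\label{eq:incl}
H(s,D)\cong H(s,D')\quad\text{if all $s_x-j$ with $D_x<j\le D'_x$ are invertible.}
\end{equation}
Indeed, $d+\theta_s$ acts on the graded piece spanned by $(z-x)^{-j}$ as multiplication by $s_x-j$.

Let $D=\fl\alpha$ be the coordinatewise integer part of a point $\alpha\in V_\R$ off the walls. The degree of $D$ on $C_i$ lies between $1-|S_i|$ and $-1$. So there is an exact sequence of projective modules, compatible with base change,
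\[
0\to F_D\to H(s,D)\to H^1(\sO(D))\to0,\qquad F_D=H^0(\Omega^1(\Sigma+D)).
\]
The module $\gr_D=F_D\oplus H^1(\sO(D))$ does not depend on $s$. For rational $\alpha$ we have $H(\alpha)=H(\alpha,\fl\alpha)$, and $F=F_{\fl\alpha}$ is the Hodge filtration.

\subsection{Frobenius}

Choose a transcendence basis $\underline y$ of $k$ over $\Q$. For a prime $p$, let $\F$ be an algebraic closure of $\F_p(\underline y)$ and put $W=W(\F)$. Embed $k$ into an algebraic closure of $W[1/p]$ by sending $\underline y$ to its Teichm\"uller lift. By Hensel's lemma, a given non-zero element of $k$ is a unit of $W$ for all large $p$. We always take $p$ large, so $p$ is odd and the points of $S$ stay distinct in $\F$.

Let $\alpha\in V_\Q$ be off the walls, with denominator $d$ prime to $p$. The maximal abelian cover $Y\to C$ of exponent $d$ unramified outside $\Sigma$ is smooth over $W$. The module $H_W(\alpha)=H(\alpha,\fl\alpha)$, taken over $W$, is a direct summand of $H^1_{\rm dR}(Y/W)$. Write $\bar H(\alpha)$ for its reduction modulo $p$.

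The crystalline Frobenius $\phi$ maps $H_W(\alpha)$ to $H_W(p\alpha)$ and is divisible by $p$ on $F$. The reductions of $\phi/p$ on $F$ and of $\phi$ on $H_W(\alpha)/F$ define a $p$-linear bijection \cite{Maz73}
\[
\Phi\colon\gr_D\to\bar H(p\alpha)=H(0,\fl{p\alpha}),\qquad D=\fl\alpha.
\]
We have $pD\le\fl{p\alpha}\le pD+(p-1)\Sigma$. By \eqref{eq:incl}, the spaces $H(0,D')$ over $\F$ with $D'$ in this range are all identified with $H(0,pD)$; compare \cite{Har98}.

\begin{lem}\label{lem:frob}
The map $\Phi\colon\gr_D\to H(0,pD)$ depends only on $D$.
\end{lem}

\begin{proof}
Cover $C$ by affine open sets with lifts $\phi_i$ of Frobenius, on the $p$-adic completions, which are logarithmic along $\Sigma$. Near $x\in\Sigma$ one may take the lift sending $z-x$ to $(z-x)^p$. Then $\phi_i(f^m)\in f^{pm}(1+p\sO)$ for $m\in V_\Z$. So $\phi_i$ extends to $Y$, with $\phi_i(f^\alpha)\in f^{p\alpha}(1+p\sO)$.

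For a logarithmic form $\eta$ on $C$, put $\zeta_i(\eta)=\phi_i(\eta)/p$ modulo $p$. Let $h_{ij}$ be the $p$-linear homotopy between $\zeta_i$ and $\zeta_j$ given by $(\phi_j-\phi_i)/p$, as in \cite[\S2, \S4.2]{DI87}. As $Y\to C$ is log \'etale, the corresponding maps for $Y$ are the pullbacks of these.

We compute $\phi$ on the logarithmic \v Cech--de Rham complex of $Y$, see \cite{Kat89}. A cocycle $(g_{ij}f^\alpha)$ representing a class in $H^1(\sO(D))$ is sent to $(g_{ij}^pf^{p\alpha})$. A form in $F_D$, written locally as $gf^\alpha\eta$ with $g\in\sO(D)$, is sent by $\phi/p$ to
\[
\big(g^pf^{p\alpha}\zeta_i(\eta),\ g^pf^{p\alpha}h_{ij}(\eta)\big).
\]
After the factor $f^{p\alpha}$ is removed, these are cocycles for $H(0,pD)$ in which $\alpha$ does not appear.
\end{proof}

The Jacobian $J$ of $Y$ has good reduction and $\F$ is algebraically closed. So all geometric endomorphisms of $J$ are defined over $W$, and they commute with $\phi$. Let $E_W(\alpha)$ be the intersection of $\End H_W(\alpha)$ with the span of $E(\alpha)$. It is an order in a semisimple algebra. Its reduction $\bar E(\alpha)$ is a subalgebra of $\End\bar H(\alpha)$ which preserves $F$.

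\begin{lem}\label{lem:endfrob}
We have $\bar E(p\alpha)=\{\Phi\gr(a)\Phi^{-1}\mid a\in\bar E(\alpha)\}$.
\end{lem}

\begin{proof}
Choose a complement of $F$ in $H_W(\alpha)$. Then $\phi$ is the composite of ${\rm diag}(p,1)$ with a semilinear bijection lifting $\Phi$. An element $a\in E_W(\alpha)$ is block triangular, so $\phi a\phi^{-1}$ is integral and reduces to $\Phi\gr(a)\Phi^{-1}$.

It remains to see that the map $E_W(\alpha)\to E_W(p\alpha)$ is onto. Conjugation by $\phi$ acts on $\End(J)\otimes W$ through the Frobenius of $W$. It therefore maps the sublattice $\Lambda(\alpha)=\pi_\alpha(\End(J)\otimes W)\pi_\alpha$ bijectively onto $\Lambda(p\alpha)$. Hence the colength of $\Lambda(\alpha)$ in $E_W(\alpha)$ does not decrease when $\alpha$ is multiplied by $p$. Since $\alpha$ is periodic modulo $V_\Z$, the colength is constant.
\end{proof}

\section{Hodge filtrations along a line}

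\noindent
This section takes place in characteristic zero, apart from the final corollary.

\subsection{Formulation}

Let $\fh\subset V$ be an affine subspace defined over $\Q$ and not contained in a wall. Let $\fh_0$ be its direction, and fix a non-zero vector $v=(v_i)\in\fh_0(\R)$. Over the function field $k(\fh)$, the isomorphisms \eqref{eq:incl} identify all the spaces $H(s,D)$. We obtain one vector space $H=\bigoplus H_i$ with subspaces $F_D=\bigoplus F_{i,D}$.

A point $\alpha\in\fh(\R)$ is \emph{regular} if it lies on no rational hyperplane of $\fh$. For such a point we put
\[
\Pi(\alpha)=\{\fl{\alpha+tv}\mid t\in\R,\ \alpha+tv\text{ off the walls}\}.
\]
A correspondence $Z\subset C\times C$ is \emph{$\fh$-admissible} if there is a unit $\xi$ on $Z^\circ$ with $\pr_1^*\theta_s-\pr_2^*\theta_s=\dlog\xi$ for all $s\in\fh$. Formula \eqref{eq:Z} then defines $[Z]\in\End(H)$. Any other correspondence is admissible only along a locally finite union of proper affine subspaces of $\fh(\R)$.

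\begin{defn}
Let $\sE\subset\sA$ be unital subalgebras of the algebra of $r\times r$ matrices over a field. We call $\sA$ \emph{triangular over} $\sE$ if, over the algebraic closure, there are orthogonal idempotents $e_1,\dots,e_r\in\sE$ with sum $1$ such that
\[
e_i\sA e_j=0\ \text{ for } i<j,\qquad e_i\sA e_i\subset\sE\ \text{ for all } i.
\]
Some of the $e_i$ may be zero.
\end{defn}

By Chevalley's theorem this is a constructible condition on the pair $(\sE,\sA)$.

\begin{prop}\label{prop:line}
Let $\alpha$ be regular, and let $D$ run through $\Pi(\alpha)$.
\begin{itemize}
\item[(1)] If $v_i\ne0$, then $\bigcap_DF_{i,D}=0$ and $\sum_DF_{i,D}=H_i$.
\item[(2)] Suppose that all $v_i$ are non-zero. Let $\sA\subset\End(H)$ be the algebra preserving all $F_D$. There is a finite set $\sZ$ of $\fh$-admissible correspondences whose span $\sE$ is a subalgebra of $\sA$ over which $\sA$ is triangular.
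\end{itemize}
\end{prop}

\subsection{The Mellin transform}

A \emph{difference module} is a finite-dimensional $\C(\sigma)$-vector space with a bijection, the shift, which is semilinear for $\sigma\mapsto\sigma+1$. Let $\sP$ be a regular holonomic $\mathcal D$-module on $\G_m={\rm Spec}\,\C[t^{\pm1}]$, or the corresponding perverse sheaf. Its Mellin transform is the difference module
\[
\fM(\sP)=\Gamma(\G_m,\sP)\otimes_{\C[\sigma]}\C(\sigma),\qquad\sigma=-t\partial_t .
\]
We use the following facts, see \cite[\S1]{LS91}.
\begin{itemize}
\item The functor $\fM$ is exact. It kills the rank one local systems $t^\tau$. It sends the other simple objects to pairwise non-isomorphic simple difference modules.
\item For all but finitely many $\tau\in[0,1]$, the cohomology of $\sP\otimes t^\tau$ sits in degree $0$ and agrees with its cohomology with compact support. It is the fibre of $\fM(\sP)$ at $\sigma=\tau$.
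\item The skyscraper $\delta_c$ at $c\in\C^\times$ is sent to a module of rank one, with a basis vector on which the shift is the constant $c$.
\end{itemize}

Our Hodge modules are complex direct summands of rational mixed Hodge modules, so the theory of \cite{Sai90} applies to them.

\begin{lem}\label{lem:hodge}
Let $\V$ be an irreducible polarizable complex variation of Hodge structure on a dense open set $B\subset\G_m$, with quasi-unipotent local monodromy. Assume that $\V$ does not extend to a local system on $\G_m$. Let $a$ and $b$ be the smallest and the largest index $j$ with $\gr^j_F\V\neq 0$. Then each of
\[
\gr_F^{a}\IH^1(\P^1,\V\otimes t^\tau),\qquad\gr_F^{b+1}\IH^1(\P^1,\V\otimes t^\tau)
\]
is non-zero for infinitely many rational $\tau\in[0,1]$.
\end{lem}

\begin{proof}
By complex conjugation it is enough to treat the second space. Let $\mathcal F_\tau$ be the extension of $F^b$ inside the Deligne extension of $\V\otimes t^\tau$ whose residues have eigenvalues in $(-1,0]$. By \cite{Zuc79} and \cite{Sai91}, the space in question is $H^0(\P^1,\Omega^1\otimes\mathcal F_\tau)$. So its dimension is at least $\deg\mathcal F_\tau-\rank\mathcal F_\tau$.

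The degree of $\mathcal F_\tau$ is the parabolic degree of $F^b$ plus the sum of its local exponents, normalized to lie in $[0,1)$. The parabolic degree is independent of $\tau$. By the curvature formula for the top Hodge bundle it is non-negative, and it vanishes only if $F^b$ is flat \cite{Sim90}.

As $\tau$ runs through $[0,1]$, each exponent at $0$ or $\infty$ has mean $1/2$. Therefore the mean of the step function $\deg\mathcal F_\tau-\rank\mathcal F_\tau$ is the parabolic degree plus the sum of the exponents at the points of $\G_m\setminus B$. If $a<b$, then $F^b$ is not flat and the first term is positive. If $a=b$, then $\V$ is unitary and has non-trivial monodromy at some point of $\G_m$, so the second term is positive.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:line}}

Let $X$ be one of $H_i$, $H_i^\vee$ and $\End(H)$. Correspondingly, let $X_D$ be $F_{i,D}$, its annihilator, or the stabilizer of $F_D$. We have to study
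\[
\sK=\bigcap_{D\in\Pi(\alpha)}X_D .
\]
Let $V'\subset\fh_0(\R)$ be the smallest rational subspace containing $v$, and put $\Lambda=V'\cap V_\Z$. By \eqref{eq:shift}, each $\lambda\in\Lambda$ acts semilinearly on $X$ and carries $X_D$ to $X_{D+\lambda}$.

\begin{claim}\label{cl:shift}
The space $\sK$ is stable under $\Lambda$. It lies in $X_{\fl{\alpha'}}$ for every $\alpha'\in\alpha+V'$ off the walls.
\end{claim}

\begin{proof}
Choose a finite set $\Pi\subset\Pi(\alpha)$ with $\sK=\bigcap_{D\in\Pi}X_D$. If $\lambda\in\Lambda$ is close enough to the line $\R v$, then $\Pi+\lambda\subset\Pi(\alpha)$. The shift of $\sK$ by $\lambda$ then contains $\sK$, and the two are equal because they have the same dimension. By Kronecker's theorem $\Lambda$ is dense in $V'/\R v$, so these $\lambda$ generate $\Lambda$. By the same density, $\fl{\alpha'}+\lambda\in\Pi(\alpha)$ for some $\lambda\in\Lambda$. This gives the second assertion.
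\end{proof}

Choose $m\in\Lambda$ with $m_i\ne0$ whenever $v_i\ne0$. As $\alpha$ is regular, the set of divisors $\fl{\alpha+\tau m}$, for $\tau\in\R$ off the walls, does not change when $\alpha$ is moved slightly in $\fh(\R)$. Take a rational point $\alpha^*\in\fh$ close to $\alpha$. We assume that it avoids finitely many proper closed subsets of $\fh$, so that the subspaces under discussion specialize with their generic dimensions to the line $s=\alpha^*+\sigma m$.

On this line, $H$ specializes to a difference module $M=\bigoplus M_i$. By Claim~\ref{cl:shift}, $\sK$ specializes to a difference submodule, again denoted by $\sK$. For all but finitely many rational $\tau\in[0,1]$, its fibre at $\tau$ lies in the subspace defined by the Hodge filtration of $H(\alpha^*+\tau m)$. Let $\sL$ be the local system of finite order on $C^\circ$ given by $\alpha^*$, and put $g=f^m$.

\medskip

\emph{Proof of (1).} The function $g$ is non-constant on $C_i$, and $\sL$ has non-trivial monodromy at each point of $S_i$. Hence $M_i$ is the Mellin transform of the intermediate extension of the unitary local system $g_*(\sL|_{C_i})$. In particular $M_i$ is semisimple. Each of its simple submodules, and each of its simple quotients, has fibres $\IH^1(\P^1,\V\otimes t^\tau)$ with $\V$ as in Lemma~\ref{lem:hodge} and $a=b=0$. By that lemma, no simple submodule has almost all fibres inside $F^1$, and no simple quotient has $F^1=0$ on almost all fibres. So $\sK=0$ for $X=H_i$ and for $X=H_i^\vee$.

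\medskip

\emph{Proof of (2).} Now $X=\End(H)$, and we write $\sA$ also for its specialization $\sK$. Put
\[
h=\pr_2^*g/\pr_1^*g\colon C^\circ\times C^\circ\to\G_m,\qquad\mathbb L=\sL^{-1}\boxtimes\sL .
\]
By Poincar\'e duality and the K\"unneth formula, $\End H(\alpha^*+\tau m)$ is the cohomology group $H^2(C^\circ\times C^\circ,\mathbb L\otimes h^\tau)$. This Hodge structure is pure of weight $2$. Its $F^1$ is the stabilizer of the Hodge filtration, and its $F^2$ is orthogonal to $F^1$ for the trace form.

It follows that $\End(M)=\fM(\sP)$, where $\sP={}^pH^0Rh_*\mathbb L[2]$. This mixed Hodge module has weights $\ge2$. By purity of the fibres, $\End(M)=\fM(W_2\sP)$. Choose a dense open set $B\subset\G_m$, defined over $k$ and depending only on $m$, over which $h$ is topologically locally trivial. Then
\[
W_2\sP=\sP_0\oplus\IC(\V),
\]
where $\sP_0$ is a sum of skyscrapers outside $B$. The polarizable variation $\V\subset R^1h_*\mathbb L$ on $B$ has Hodge indices in $\{0,1\}$. In particular $\End(M)$ is a semisimple difference module.

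The submodule $\sE'=\fM(\sP_0)$ is the sum of all submodules isomorphic to some $\fM(\delta_c)$. These rank one modules are closed under duals and tensor products. Hence $\sE'$ is a subalgebra, the trace form is non-degenerate on it, and its orthogonal complement is $\fM(\IC(\V))$. Thus $\sE'$ is a semisimple algebra. It contains every endomorphism which commutes with the shift.

We can also describe $\sE'$ as the kernel of restriction to $h^{-1}(B)$. By the Gysin sequence, this kernel is spanned by the classes of those components $Z$ of $h^{-1}(\G_m\setminus B)$ on which $\mathbb L$ is trivial. Both projections are non-constant on such a component. Let $\sZ$ be the set of $\fh$-admissible components, and let $\sE\subset\End(H)$ be their span. For general $\alpha^*$, the local system $\mathbb L$ is trivial on no other component, so $\sE'$ is the specialization of $\sE$.

For $D\in\Pi(\alpha)$, the operators $[Z]$ preserve $F_D$ at the rational points $s\in\fh$ off the walls with $\fl s=D$. These points are Zariski dense, so $\sE\subset\sA$. On the line we obtain
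\[
\sA=\sE'\oplus\sJ,\qquad\sJ=\sA\cap\fM(\IC(\V)).
\]

\begin{claim}\label{cl:iso}
The trace form vanishes on $\sJ\times\sJ$.
\end{claim}

\begin{proof}
Otherwise, by semisimplicity, it is non-degenerate on a non-zero difference submodule $\sN\subset\sJ$. Almost all fibres $\sN_\tau$ lie in $F^1$, and therefore satisfy $\sN_\tau\cap F^2=0$.

By \cite[Prop.~1.13]{Del87} we can write $\V=\bigoplus\V_j\otimes A_j$. Here the $\V_j$ are irreducible variations, pairwise non-isomorphic as local systems, and the $A_j$ are constant Hodge structures. We normalize the lowest Hodge index of each $\V_j$ to be $0$. A simple submodule of $\sN$ has fibres $\IH^1(\P^1,\V_j\otimes t^\tau)\otimes a$ for some non-zero $a\in A_j$, with $\V_j$ as in Lemma~\ref{lem:hodge}.

By that lemma, $\gr^0_F$ of the first factor is non-zero for infinitely many $\tau$. As the fibres lie in $F^1$, this forces $a\in F^1A_j$. Since $\V$ has Hodge indices at most $1$, the variation $\V_j$ then has the single index $0$. By the lemma again, $F^1$ of the first factor is non-zero for infinitely many $\tau$. For these $\tau$ we get $\sN_\tau\cap F^2\ne0$, a contradiction.
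\end{proof}

So $\sJ$ is the kernel of the trace form on $\sA$, and hence a nilpotent two-sided ideal. Each $\sJ^jM$ is a difference submodule of the semisimple module $M$. Choose a projector $z_j$ onto it which commutes with the shift. Then $z_j\in\sE'$. Since $\sJ^jM$ is stable under $\sE'$, we have $(1-z_j)\sE'z_j=0$. As $\sE'$ is semisimple, $z_j$ is central in $\sE'$.

The $e_j=z_{j-1}-z_j$ are orthogonal central idempotents of $\sE'$ with sum $1$. They satisfy $e_i\sJ e_j=0$ for $i\le j$, because $\sJ z_{j-1}M=z_jM$. Thus $\sA$ is triangular over $\sE'$.

This holds at the generic points of a Zariski dense family of lines in $\fh$. By constructibility, $\sE$ is a subalgebra and $\sA$ is triangular over it at the generic point of $\fh$. \qed

\medskip

\begin{cor}\label{cor:spread}
Let $\alpha$ be regular. There are a finite set $\Pi\subset\Pi(\alpha)$ containing $\fl\alpha$ and a polynomial $\Delta\in k[s]$, non-zero on $\fh$, with the following properties. Let $p$ be large, and let $\gamma\in\fh(\Q)$ be a $p$-integral point off the walls with $\fl\gamma=\fl\alpha$ and $\Delta(\gamma)\in W^\times$.
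\begin{itemize}
\item[(0)] Over $\F$, the inclusions from $\min\Pi$ identify all $H(\gamma,D)$, $D\in\Pi$, with $\bar H(\gamma)$.
\item[(1)] If $v_i\ne0$, the subspaces $F_{i,D}$ with $D\in\Pi$ span $\bar H(\gamma_i)$ and have intersection zero.
\item[(2)] If all $v_i$ are non-zero, the $[Z]$ with $Z\in\sZ$ span a subalgebra $\sE_W\subset E_W(\gamma)$ which is a direct summand of $\End H_W(\gamma)$. The algebra preserving all $F_D\subset\bar H(\gamma)$, $D\in\Pi$, is triangular over $\sE_W/p$.
\end{itemize}
\end{cor}

\begin{proof}
Choose $\Pi$ so that it computes the intersections and sums in Proposition~\ref{prop:line}. Spread out over a finitely generated subring $R\subset k$. On a principal open subset of the model of $\fh$ over $R$, all subspaces involved are subbundles whose formation commutes with base change. After shrinking it, the constructible condition in (2) holds at every point. For large $p$ we have $R\subset W$, and $\gamma$ is a $W$-point of this open subset.
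\end{proof}

\section{Equidistribution of digits}

\subsection{Generic sequences}\label{ss:gen}

Let $\chi=\chi_\nu$ be a sequence of torsion points of $V_\R/V_\Z$ which have no zero coordinate and whose orders tend to infinity. We usually omit the index $\nu$. Asymptotic notation refers to $\nu\to\infty$.

We call the sequence \emph{generic} if, for every linear form $\psi\colon V_\Z\to\Z$, the value $\psi(\chi)\in\Q/\Z$ is either eventually constant or of order tending to infinity. A diagonal argument shows that every sequence as above has a generic subsequence. The forms of the first kind make up a saturated subgroup. Their values cut out a coset $T'$ of a subtorus, of positive dimension, which contains $\chi_\nu$ for large $\nu$. Let $\fh\subset V$ be a rational affine subspace whose real points map onto $T'$.

Fix a generic sequence and an integer $N\ge1$ such that $NT'$ is a subtorus. Fix also integers $d=d_\nu$ divisible by $N$ and by $\ord\chi$. We put
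\[
\Omega=\{u\in(\Z/d)^\times\mid u\equiv1\bmod N\}.
\]
Then $u\chi\in T'$ for $u\in\Omega$. A statement holds for \emph{almost all} $u$ if it fails for $o(|\Omega|)$ elements of $\Omega$.

\begin{lem}\label{lem:equi}
The points $u\chi$, for $u\in\Omega$, become equidistributed in $T'$.
\end{lem}

\begin{proof}
Let $\psi$ be non-constant on $T'$ and let $n=\ord\psi(\chi)$, which tends to infinity. The image of $\Omega$ in $(\Z/n)^\times$ has index at most $N$. Expanding its indicator function in characters gives Gauss sums, each of absolute value at most $\sqrt n$. So the mean of $\exp(2\pi iu\psi(\chi))$ is at most $N\sqrt n/\varphi(n)$ in absolute value. Now apply Weyl's criterion.
\end{proof}

\begin{lem}\label{lem:prime}
There are primes $p=p_\nu\equiv1\bmod N$ with $p\nmid d$ and $(\log d)^2\le p\le2(\log d)^2$ which have the following property. Let $\Delta\in k[s]$ be non-zero on $\fh$, and let $\sB\subset\fh(\R)$ be bounded. Then for almost all $u$, we have $\Delta(\gamma)\in W^\times$ at every lift $\gamma\in\sB$ of $u\chi$. The same primes can be chosen for two generic sequences with the same $N$ and $d$.
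\end{lem}

\begin{proof}
Take the norm of $\Delta$ to $\Q(\underline y)[s]$ and clear denominators. Some monomial in $\underline y$ has a coefficient $\delta\in\Z[s]$ which is non-zero on $\fh$. For large $p$, the element $\Delta(\gamma)$ is a unit whenever $\delta(\gamma)$ is a $p$-adic unit.

By Lemma~\ref{lem:equi}, for almost all $u$ the polynomial $\delta$ vanishes at none of the boundedly many lifts $\gamma\in\sB$. Then $d^{\deg\delta}\delta(\gamma)$ is a non-zero integer of size $d^{O(1)}$, so it has $O(\log d)$ prime factors. On the other hand, there are $\gg(\log d)^2/\log\log d$ primes satisfying the stated conditions on $p$. So the proportion of bad $u$, averaged over these primes, tends to zero. There are countably many $\Delta$, and it suffices to consider countably many $\sB$. A diagonal argument finishes the proof.
\end{proof}

We fix such primes. Multiplication by $p$ permutes $\Omega$.

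\subsection{Short vectors}

A sequence of \emph{short vectors} consists of non-zero vectors $w=w_\nu\in\fh_0(\Q)$ such that
\[
w\equiv q\chi\bmod V_\Z\ \text{ for some } q=q_\nu\in N\Z,\qquad|w|\le d^{-\kappa},
\]
where $\kappa>0$ is fixed. The box principle, applied to the multiples of $N\chi$ in the torus $NT'$, gives such a $w$ with $|w|\ll(\ord\chi)^{-1/|\Sigma|}$. So short vectors exist as soon as $\ord\chi$ exceeds a fixed positive power of $d$. We fix them and assume, after passing to a subsequence, that $w/|w|$ converges. We call its limit $v$ the \emph{direction}.

\begin{lem}\label{lem:sieve}
Let $I$ be an interval of at least $d^{\kappa/2}$ integers, and let $\Omega'\subset\Omega$. For large $\nu$, all but at most $2|\Omega'|$ elements $u\in\Omega$ admit an $n\in I$ with $u+nq\in\Omega\setminus\Omega'$.
\end{lem}

\begin{proof}
Let $\omega$ be the number of primes dividing $d$, so that $2^\omega=d^{o(1)}$. Put $\varrho=\prod(1-1/\ell)\ge2^{-\omega}$, the product being taken over the primes $\ell\mid d$ with $\ell\nmid q$. By inclusion and exclusion, for each $u\in\Omega$ the number of $n\in I$ with $u+nq\in\Omega$ is
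\[
\varrho|I|+O(2^\omega)=(1+o(1))\varrho|I|.
\]
The same holds for $u-nq$. Now count the pairs $(u,n)$ with $u$ exceptional and $u+nq\in\Omega$. There are at least $(1-o(1))\varrho|I|$ of them for each exceptional $u$. There are at most $(1+o(1))\varrho|I||\Omega'|$ in total, since $u+nq$ lies in $\Omega'$.
\end{proof}

\subsection{Frobenius-stable subspaces}

We treat two cases together. In the first, $X=\bar H$, $X_D=F_D$, and $\phi_X$ is the restriction of $\Phi$ to $F_D$. In the second, $X=\End\bar H$, $X_D$ is the stabilizer of $F_D$, and $\phi_X(a)=\Phi\gr(a)\Phi^{-1}$. In both cases $\phi_X$ is a $p$-linear map from $FX(\beta):=X_{\fl\beta}\subset X(\beta)$ to $X(p\beta)$. These objects depend only on $\beta$ modulo $V_\Z$, through the shifts \eqref{eq:shift}.

Let $\alpha\in\fh(\R)$ be regular, and let $\Pi$ be as in Corollary~\ref{cor:spread} for the direction $v$. Choose real numbers $t_D$ for $D\in\Pi$, with $t_{\fl\alpha}=0$, a number $\eta>0$ and an open ball $\sB_\alpha\subset\fh(\R)$ around $\alpha$ such that for large $\nu$
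\begin{equation}\label{eq:window}
\fl{\gamma+tw/|w|}=D\quad\text{for all }\gamma\in\sB_\alpha\text{ and }|t-t_D|\le\eta .
\end{equation}

\begin{prop}\label{prop:digits}
Let $Q(u)\subset X(u\chi)$, for $u\in\Omega$, be subspaces. Assume that for almost all $u$
\[
Q(u)\subset FX(u\chi)\quad\text{and}\quad Q(pu)\subset\phi_X(Q(u)).
\]
Then for almost all $u$ and every lift $\gamma\in\sB_\alpha$ of $u\chi$, we have $Q(u)\subset\bigcap_{D\in\Pi}X_D$ inside $X(\gamma)$.
\end{prop}

\begin{proof}
Fix an integer $L\geq 1$. For a lift $\beta\in V_\Q$ of $u\chi$, define subspaces $I_j(\beta)\subset X(p^j\beta)$ by
\[
I_1(\beta)=X(p\beta),\qquad I_{j+1}(\beta)=\phi_X\big(I_j(\beta)\cap FX(p^j\beta)\big).
\]
We record three properties.
\begin{itemize}
\item[(a)] For almost all $u$, we have $Q(p^ju)\subset I_j(\beta)$ for all $j\le L+1$. This follows from the hypothesis by induction on $j$.
\item[(b)] Let $j\ge2$, and identify $\bar H(p^j\beta)$ with $H(0,p\fl{p^{j-1}\beta})$. Then $I_j(\beta)$ depends only on the divisors $\fl{p^i\beta}$ with $1\le i<j$. This is Lemma~\ref{lem:frob}.
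\item[(c)] If $I_j(\beta)\not\subset FX(p^j\beta)$, then $\dim I_{j+1}(\beta)<\dim I_j(\beta)$. The dimensions never increase, so this happens for at most $r=\dim X$ values of $j$.
\end{itemize}
By (c), there is a $j$ with $2\le j\le L+1$ for which the set
\[
\Omega'=\{u\in\Omega\mid I_j(\beta)\not\subset FX(p^j\beta)\}
\]
has at most $r|\Omega|/L$ elements.

For $D\in\Pi$, consider the integers $n$ with $\big|np^j|w|-t_D\big|\le\eta$. As $p^j=d^{o(1)}$, there are at least $d^{\kappa/2}$ of them. We apply Lemma~\ref{lem:sieve}. Apart from at most $2r|\Pi||\Omega|/L$ elements, every $u\in\Omega$ admits, for each $D\in\Pi$, such an $n$ with $u+nq\in\Omega\setminus\Omega'$. The point $\beta_D=\beta+nw$ is a lift of $(u+nq)\chi$.

For $i<j$ we have $|p^i\beta_D-p^i\beta|=O(1/p)$. A coordinate in which $w$ is non-zero is non-constant on $T'$. So by Lemma~\ref{lem:equi}, for almost all $u$ these coordinates of $p^i\beta$ are too far from $\Z$ for their integer parts to change. Thus $\fl{p^i\beta_D}=\fl{p^i\beta}$ for $1\le i<j$. By (a), (b) and the definition of $\Omega'$ we obtain
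\[
Q(p^ju)\subset I_j(\beta)=I_j(\beta_D)\subset X_{\fl{p^j\beta_D}} .
\]

Suppose that $\gamma=p^j\beta-m$ lies in $\sB_\alpha$, with $m\in V_\Z$. By \eqref{eq:window} we have $\fl{p^j\beta_D}=D+m$. These divisors, and their minimum, lie between $p\fl{p^{j-1}\beta}$ and $p\fl{p^{j-1}\beta}+(p-1)\Sigma$. So the identifications just used agree, after the shift by $m$, with those of Corollary~\ref{cor:spread}(0). Hence $Q(p^ju)\subset X_D$ in $X(\gamma)$ for all $D\in\Pi$.

Multiplication by $p^j$ permutes $\Omega$. The conclusion therefore fails for a proportion at most $2r|\Pi|/L+o(1)$ of $\Omega$. As $L$ is arbitrary, this proves the proposition.
\end{proof}

\section{Proof of the Main Theorem}

\noindent
In this section $C$ has two components, and $\chi=(\chi_1,\chi_2)$ is a generic sequence as in Section~\ref{ss:gen}. We take $d=N\ord\chi$. We fix short vectors, with direction $v=(v_1,v_2)$.

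\subsection{The balanced case}

\begin{prop}\label{prop:bal}
Assume that $v_1\ne0$ and $v_2\ne0$. Then there is a finite set of $\fh$-admissible correspondences which span $E(\chi)$ for all large $\nu$.
\end{prop}

\begin{proof}
Choose a regular point $\alpha$, and let $\sZ$, $\Pi$ and $\Delta$ be as in Corollary~\ref{cor:spread}. By Lemma~\ref{lem:endfrob}, the spaces $Q(u)=\bar E(u\chi)$ satisfy the hypothesis of Proposition~\ref{prop:digits}. By Lemma~\ref{lem:equi}, a positive proportion of the points $u\chi$ have a lift in $\sB_\alpha$. Together with Lemma~\ref{lem:prime}, this gives for large $\nu$ a lift $\gamma\in\sB_\alpha$ such that $\Delta(\gamma)$ is a unit and $\bar E(\gamma)$ preserves all $F_D$ with $D\in\Pi$.

By Corollary~\ref{cor:spread}(2), there are orthogonal idempotents $e_i\in\sE_W/p$ with sum $1$ such that
\[
e_i\bar E(\gamma)e_j=0\ \text{ for } i<j,\qquad e_i\bar E(\gamma)e_i\subset\sE_W/p .
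\]
Lift them to orthogonal idempotents of $\sE_W$ with sum $1$. For $i<j$, the direct summand $e_iE_W(\gamma)e_j$ of $E_W(\gamma)$ has zero reduction, so it is zero. Since $E_W(\gamma)[1/p]$ is semisimple, $e_jE_W(\gamma)e_i$ is zero as well.

Hence $\bar E(\gamma)=\bigoplus_ie_i\bar E(\gamma)e_i=\sE_W/p$. By Nakayama's lemma $E_W(\gamma)=\sE_W$, so $\sZ$ spans $E(\gamma)$. By Lemma~\ref{lem:gal} it spans $E(\chi)$.
\end{proof}

\subsection{The unbalanced case}

\begin{prop}\label{prop:unbal}
Assume that $v_2=0$. Then $E(\chi_1,\chi_2)=0$ for infinitely many $\nu$.
\end{prop}

\begin{proof}
Suppose that $E(\chi_1,\chi_2)\ne0$ for all large $\nu$. Put $d_i=\ord\chi_i$ and $\varepsilon=1/(8|S|)$. After passing to a subsequence we are in one of two cases.

\medskip

\emph{Case 1: $d_2>d^\varepsilon$.} The sequence $\chi_2$ is then generic on the single component $C_2$, and it has short vectors of its own, for the same $N$ and $d$. Choose the primes of Lemma~\ref{lem:prime} for $\chi$ and $\chi_2$ simultaneously.

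Let $Q(u)\subset\bar H(u\chi_2)$ be the sum of the images of the maps $\bar H(u\chi_1)\to\bar H(u\chi_2)$ which belong to $\bar E(u\chi)$. By Lemma~\ref{lem:gal}, $Q(u)\ne0$ for all $u$.

Let $\alpha$ be regular, and apply Proposition~\ref{prop:digits} to the spaces $\bar E(u\chi)$. Since $v_2=0$, all $D\in\Pi$ have the same second component. By Corollary~\ref{cor:spread}(1), the $F_{1,D}$ span $\bar H(u\chi_1)$. It follows that $Q(u)\subset F$ for almost all of those $u$ for which $u\chi$ has a lift in $\sB_\alpha$. Finitely many of the balls $\sB_\alpha$ cover $T'$ up to a set of arbitrarily small measure. So by Lemma~\ref{lem:equi} we have $Q(u)\subset F$ for almost all $u$.

If $Q(u)\subset F$, then for each of the maps $a$ above, $\gr(a)$ vanishes on $\bar H(u\chi_1)/F$ and has image in $Q(u)$. Lemma~\ref{lem:endfrob} then gives $Q(pu)\subset\Phi(Q(u))$. Thus Proposition~\ref{prop:digits} applies to the sequence $\chi_2$, with $X=\bar H$ and the subspaces $Q(u)$. By Corollary~\ref{cor:spread}(1), $Q(u)=0$ for some $u$. This is a contradiction.

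\medskip

\emph{Case 2: $d_2\le d^\varepsilon$.} For large $\nu$ we have $d_1\ge d/(Nd_2)\ge d^{1/2}$. By inclusion and exclusion, as in Lemma~\ref{lem:sieve}, there are $|S|$ distinct integers $j$ with
\[
j\equiv1\bmod d_2,\qquad\gcd(j,d)=1,\qquad d^{2\varepsilon}\le j\le d^{2\varepsilon}+d^{3\varepsilon/2}.
\]
By Lemma~\ref{lem:gal}, $E(j\chi_1,\chi_2)\ne0$ for each of them. So each $\pi_{j\chi_1}$ has a non-zero component in a simple factor of $\mathsf E_d$ in which $\pi_{\chi_2}$ has one. There are at most $\dim H(\chi_2)<|S|$ such factors. Hence $E(j\chi_1,j'\chi_1)\ne0$ for two of these integers $j\ne j'$.

Consider the sequence $\chi'=(j\chi_1,j'\chi_1)$, of order $d_1$. Pass to a generic subsequence, with associated integer $N'$. The box principle gives a non-zero vector $w_1\equiv q\chi_1$ with $N'\mid q$ and $|w_1|\ll d^{-1/(2|S|)}$. The vector $(jw_1,j'w_1)$ is congruent to $q\chi'$ and has length $\ll d^{-1/(4|S|)}$. For large $\nu$ it therefore lies in the Lie algebra of the subtorus attached to $\chi'$. These are short vectors for $\chi'$. As $j/j'\to1$, both components of their direction are non-zero.

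By Proposition~\ref{prop:bal}, one fixed correspondence $Z$ is admissible for $\chi'$ along a subsequence. This means that
\[
(j\pr_1^*-j'\pr_2^*)\chi_1=0\quad\text{in }H^1(Z^\circ,\Z)\otimes\Q/\Z .
\]
The map $\pr_1^*\colon H^1(U,\Z)\to H^1(Z^\circ,\Z)$ is injective. So $x\pr_1^*-\pr_2^*$ is injective for all but finitely many $x\in\Q$. Since $j/j'\to1$ and $j\ne j'$, the map $j\pr_1^*-j'\pr_2^*$ is injective for large $\nu$. A non-zero maximal minor of it kills $\chi_1$. Thus $d_1\ll d^{2\varepsilon|S|}=d^{1/4}$, which contradicts $d_1\ge d^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Enumerate the correspondences over $k$. Suppose that the theorem is false. Then for each $\nu$ there is a pair $\chi_\nu=(\chi_1,\chi_2)\in T\times T$ such that $E(\chi_1,\chi_2)$ is not spanned by the admissible ones among the first $\nu$ correspondences. Each single space $E(\chi_1,\chi_2)$ is spanned by finitely many correspondences, so $\ord\chi_\nu\to\infty$.

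These spaces are non-zero, so the supports $S_i$ of the $\chi_i$ have at least three elements. After passing to a subsequence, the $S_i$ are fixed, the sequence is generic, and it has short vectors with a direction $v\neq 0$. Proposition~\ref{prop:bal} excludes the case that both $v_i$ are non-zero. Proposition~\ref{prop:unbal} excludes $v_2=0$. It also excludes $v_1=0$, because $E(\chi_2,\chi_1)\ne0$.
\end{proof}

\section{Applications}

\noindent
Let $\sZ$ be a finite set of correspondences as in the Main Theorem. For $Z\in\sZ$, the maps $\pr_i^*\colon H^1(U,\Z)\to H^1(Z^\circ,\Z)$ are injective. So the induced maps on $T$ have finite kernel.

\subsection{Multiplicities}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $c$ be the sum, over $Z\in\sZ$, of the orders of the kernels of $\pr_2^*$ on $T$. For given $\alpha$, there are at most $c$ pairs $(Z,\alpha')$ such that $Z$ is admissible for $(\alpha,\alpha')$. Hence
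\[
\dim\mathsf E_n\pi_\alpha=\sum_{\alpha'}\dim E(\alpha,\alpha')\le c .
\]
The $\pi_\alpha$ add up to $1$, so every simple factor of $\mathsf E_n$ is a matrix algebra of size at most $c$. If a simple abelian variety $A$ has multiplicity $\mu$ in $J_n$, then $\mathsf E_n$ has a simple factor of size at least $\mu$. So $\mu\le c$.

If $A$ is a factor of $P_\alpha$, then $\Q(\zeta_d)$ acts on the $A$-isotypic part of $P_\alpha$. This gives $\varphi(d)\le2c\dim A$.
\end{proof}

\subsection{Isogenies for general exponents}

\begin{lem}\label{lem:graph}
If $\pr_1^*H^1(U,\Q)\subset\pr_2^*H^1(U,\Q)$ in $H^1(Z^\circ,\Q)$, then $Z$ is the graph of an automorphism of $U$.
\end{lem}

\begin{proof}
The two spaces have the same dimension, so they are equal. Take residues on the smooth compactification of $Z^\circ$. Then $\pr_i^*H^1(U,\Q)$ becomes the span of the divisors $\pr_i^*([a]-[b])$ with $a,b\in S$. The non-zero elements of minimal support are the multiples of these divisors. As $|S|\ge3$, there is a permutation $a\mapsto a'$ of $S$ with $\pr_1^{-1}(a)=\pr_2^{-1}(a')$.

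Write $z_1,z_2$ for the two coordinates. It follows that on $Z$ the form $\dlog\frac{z_1-a}{z_1-b}$ is a constant multiple of $\dlog\frac{z_2-a'}{z_2-b'}$. Divide this relation by the one for $a$ and a third point $e\in S$. We find that $\frac{z_1-e}{z_1-b}$ is a constant multiple of $\frac{z_2-e'}{z_2-b'}$. So $Z$ is the graph of a M\"obius transformation, and this transformation sends each $a\in S$ to $a'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obv}]
Suppose that $Z\in\sZ$ is not the graph of an element of $\Aut(U)$. By Lemma~\ref{lem:graph}, some integral linear form on $H^1(Z^\circ,\Z)$ vanishes on the image of $\pr_2^*$ but not on that of $\pr_1^*$. Its pullback $\psi_Z$ under $\pr_1^*$ is non-zero, and $\psi_Z(\alpha)=0$ whenever $Z$ is admissible for some $(\alpha,\alpha')$.

Let $\Theta$ be the union of the kernels of the $\psi_Z$, of the coordinates $\alpha_x$, and of one non-zero coordinate of $\iota^*-1$ for each $\iota\ne1$ in $\Aut(U)$. The complement of $\Theta$ is stable under multiplication by units.

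For $\alpha\notin\Theta$, the space $E(\alpha,\alpha')$ is spanned by the graphs of those $\iota$ with $\iota^*\alpha'=\alpha$. In particular $E(\alpha,\alpha)=k$. The space $\Hom(P_\beta,P_\alpha)\otimes k$ is the sum of the $E(\alpha',\beta')$, where $\alpha'$ and $\beta'$ run through the generators of the cyclic groups generated by $\alpha$ and $\beta$. This gives (1) and (2). The commutant of $\Q(\zeta_d)$ corresponds to the sum of the $E(u\alpha,u\alpha)$, so it has dimension $\varphi(d)$.

If $P_\alpha$ were of CM type, then $\Q(\zeta_d)$ would lie in a commutative semisimple subalgebra of dimension $2\dim P_\alpha=(|S|-2)\varphi(d)$. This is impossible for $|S|\ge4$, which proves (3).
\end{proof}

\subsection{Ranks of endomorphism rings}

By a \emph{torsion coset} we mean the set of torsion points of a translate, by a torsion point, of a subtorus of $H^1(U,\R/\Z)^2$.

\begin{lem}\label{lem:const}
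On each torsion coset $T'\subset T\times T$, the function $\dim E(\alpha,\alpha')$ is constant outside finitely many torsion cosets of smaller dimension.
\end{lem}

\begin{proof}
We may assume that $\dim T'>0$. Omit the coordinates which vanish on $T'$. If fewer than three remain on one of the two factors, the function is zero. Otherwise let $\fh$ be a rational affine subspace above $T'$.

Outside finitely many smaller torsion cosets, no further coordinate vanishes, and the admissible members of $\sZ$ are the $\fh$-admissible ones. Their span in $\Hom(H_1,H_2)$ has a generic dimension $e$, which is attained outside a hypersurface of $\fh$.

Suppose that the points with $\dim E(\alpha,\alpha')\ne e$ do not lie in finitely many smaller torsion cosets. There are only countably many such cosets, so these points contain a generic sequence whose coset is the closure of $T'$. By Lemma~\ref{lem:equi}, its late terms have conjugates with a lift outside the hypersurface. This contradicts Lemma~\ref{lem:gal}.
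\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
An intersection of torsion cosets is a finite disjoint union of torsion cosets. So Lemma~\ref{lem:const} and induction on the dimension show that $\dim E(\alpha,\alpha')$ is a $\Z$-linear combination of indicator functions of finitely many torsion cosets. Consider one of them, of dimension $b$, and let $N$ be the least order of its points. It contains $n^b$ points killed by $n$ if $N\mid n$, and none otherwise. Summing over $T[n]\times T[n]$ gives the formula for $\dim\mathsf E_n=\rank\End(J_n)$.
\end{proof}

\end{document}
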